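\documentclass{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem*{teoG}{Theorem G}
\newtheorem*{teoK}{Theorem K}
\theoremstyle{definition}
\newtheorem{oss}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Gradient continuity for singular orthotropic functionals]{Singular orthotropic functionals:\\ H\"older continuity of the gradient in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J75, 35B65, 49N60}
\keywords{Orthotropic functionals, singular elliptic equations, nonstandard growth, $C^{1,\alpha}$ regularity, logarithmic Sobolev inequality, Gaussian width}

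\begin{document}

\begin{abstract}
We study bounded local minimizers of the orthotropic functional with exponents $p_1\le\dots\le p_N$ and a source in $L^\gamma$, $\gamma>N$. We prove that they are of class $C^{1,\alpha}$ in the singular range $0\le 2-p_i\le c_0\,N^{-1/4}(\log N)^{-3/2}$, where $c_0$ is an absolute constant. In high dimension this reaches far below $2-2/N$, into a regime where homogeneous solutions violate the strong maximum principle for the derivatives. The proof rests on a bound for the Gaussian width of the range of the gradient. By a different method, we obtain the same conclusion under the explicit condition $\sum_{i\ge2}(2/p_i-1)_+<1$, which allows singular and degenerate directions to coexist.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Omega\subseteq\R^N$ be open, $N\ge2$, and let $1<p_1\le\dots\le p_N<\infty$. We write $W^{1,\mathbf p}_{\rm loc}(\Omega)$ for the space of functions with $u_{x_i}\in L^{p_i}_{\rm loc}(\Omega)$ for every $i$, and we consider
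\[
\mathfrak F_{\mathbf p}(u,\Omega')=\sum_{i=1}^N\frac1{p_i}\int_{\Omega'}|u_{x_i}|^{p_i}\,dx-\int_{\Omega'}f\,u\,dx,\qquad \Omega'\Subset\Omega.
\]
Its local minimizers in $W^{1,\mathbf p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ are the weak solutions, in that class, of
\begin{equation}\label{eq}
-\sum_{i=1}^N\big(|u_{x_i}|^{p_i-2}u_{x_i}\big)_{x_i}=f.
\end{equation}
Bousquet, Brasco and Leone \cite{BBL} proved that they are locally Lipschitz if $p_N\le2$ and $f\in L^\gamma_{\rm loc}$ with $\gamma>N$. They left open the continuity of the gradient for $N\ge3$, see \cite[Remark 1.2]{BBL} and also \cite[Section 7]{Mo}.

For $p_1\ge2$ and $f=0$, this question has just been answered in \cite{GLWZ,LOS}. Both proofs use that the coefficients $|u_{x_i}|^{p_i-2}$ of the linearized equation are bounded. The present paper deals with the {\it singular} case, where they are not.

\subsection{Main results}

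\begin{teoG}[Singular growth]
There is an absolute constant $c_0>0$ with the following property. Assume that
\begin{equation}\label{G}\tag{G}
2-\frac{c_0}{N^{1/4}\,(\log N)^{3/2}}\le p_1\le\dots\le p_N\le2,
\end{equation}
and let $f\in L^\gamma_{\rm loc}(\Omega)$ with $\gamma>N$. Then every local minimizer $U\in W^{1,\mathbf p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$, with $\alpha=\alpha(N,\mathbf p,\gamma)>0$. If $B_{2R}\Subset\Omega$, then
\begin{equation}\label{stima}
\|\nabla U\|_{C^{0,\alpha}(B_{R/4})}\le C,
\end{equation}
where $C$ depends only on $N,\mathbf p,\gamma,R$ and on upper bounds for $\|U\|_{L^\infty(B_{2R})}$ and $\|f\|_{L^\gamma(B_{2R})}$.
\end{teoG}

The second result has an explicit hypothesis, which puts no restriction on the exponents larger than $2$.

\begin{teoK}[General growth]
The conclusion of Theorem G holds for all exponents $1<p_1\le\dots\le p_N<\infty$ such that
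\begin{equation}\label{K}\tag{K}
\sum_{i=2}^N\omega_i<1,\qquad\mbox{where }\ \omega_i:=\Big(\frac2{p_i}-1\Big)_+.
\end{equation}
\end{teoK}

The letters refer to the main tools, Gaussian measures and a Kato inequality. Condition \eqref{K} holds whenever at most two exponents are smaller than $2$, and so it always holds in the plane. For equal exponents it reads $p>2-2/N$. The assumption $\gamma>N$ cannot be lowered, already for the Laplacian.

Applying \eqref{stima} to $U(Rx)/R$ and letting $R\to\infty$, we also get a Liouville theorem: {\it under \eqref{G} or \eqref{K}, an entire solution of \eqref{eq} with $f=0$ and at most linear growth is affine.}

\subsection{Comparison with known results}
Lipschitz regularity is proved in \cite{FF,BBLV} for equal exponents, in \cite{BB2} for $p_1\ge2$, and in \cite{BBL} for $p_N\le2$. In the plane and for $f=0$, continuity of the gradient is due to Bousquet and Brasco \cite{BB1} for equal exponents. Bousquet \cite{Bou} treated Lipschitz minimizers with different exponents. For equal exponents in the plane, H\"older continuity of the gradient was obtained by Miao and Xiao \cite{MX}, and the sharp exponent for $p>2$ by Katgi \cite{Ka}.

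The closest works are those of Lee, Ok and Stroffolini \cite{LOS} and of Guan, Liang, Wang and Zhou \cite{GLWZ}. They prove $C^{1,\alpha}$ regularity in every dimension for $p_1\ge2$ and $f=0$. For equation \eqref{eq}, this is contained in Theorem K. We know of no result in the literature on the continuity of the gradient for $N\ge3$ and equal exponents $p<2$.

\begin{oss}[Two thresholds]
If we rescale \eqref{eq} with equal exponents $p<2$ around the gradient $(1,0,\dots,0)$, we are led to the equation with exponents $(2,p,\dots,p)$. Set $m=2/(2-p)$ and $x'=(x_2,\dots,x_N)$. A computation shows that the $1$-homogeneous function
\[
w(x)=A\,|x_1|^{m-1}x_1\,\|x'\|_{\ell^{p'}}^{1-m}
\]
solves this equation in $\{x'\ne0\}$ for some $A>0$ if and only if $p<2-2/N$. Its derivative $w_{x_1}$ is non-negative and vanishes exactly on $\{x_1=0\}$. Thus, below $2-2/N$, there is a scale invariant obstruction to the usual De Giorgi argument for the derivatives.

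A second threshold comes from linear perturbation theory. For coefficient matrices at distance $\delta$ from the identity in operator norm, the conditions of Cordes \cite{Co} and Koshelev \cite{Ko} require $\delta\lesssim N^{-1/2}$. For large $N$, Theorem G goes beyond both thresholds.
\end{oss}

\begin{oss}[What is not proved]
We do not treat the whole range $1<p<2$ when $N\ge3$, and we do not claim that \eqref{G} or \eqref{K} is sharp. The constant $c_0$ is not computed. Condition \eqref{G} improves on \eqref{K} only in large dimension.
\end{oss}

\subsection{Structure of the proofs}
We use the smooth approximations of \cite{BBL} and an intrinsic scaling of the kind used in \cite{GLWZ,LOS}. Both theorems then reduce to one statement: along a blow-up sequence, the oscillation of the gradient becomes small.

For Theorem G, let $\delta$ bound $2-p_i$ and let $K$ be the range of the gradient of a blow-up limit $u$. We neglect logarithms here. The integration by parts of Naumann \cite{Na}, also used in \cite{FF,BBL}, gives a Caccioppoli inequality with Gaussian weights. Gross's hypercontractivity argument \cite{Gr} turns it into a mean value inequality with error $\delta^2N$. This shows that the Gaussian width of $K$ is at most of order $(1+\delta\sqrt N)\operatorname{diam}K$, whereas a general set can have width $\sqrt N\operatorname{diam}K$. Next we write the equation as $\Delta u=-\dv Z$, where $Z$ is essentially a $\delta$-Lipschitz function {\it of the gradient}. The effect of $Z$ on Gaussian averages is then controlled by $\delta$ times the width of $K$. Together, the two facts force $\operatorname{diam}K$ to be small as soon as $\delta^2\sqrt N$ is small.

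For Theorem K, we study the points where the limit $\Gamma$ of the ranges of the gradients can be touched by a barrier, possibly non-convex. This point of view comes from \cite{CF,Mo2}. A De Giorgi lemma shows that a cap of $\Gamma$ with height-to-width ratio $\lambda$ carries mass at least $c\,\lambda^\omega$, where $\omega<1$ by \eqref{K}. A counting argument, modelled on the isolation lemma of \cite{MVV}, then produces a conical corner of $\Gamma$ with mass bounded from below. Finally, a weighted version of the Kato inequality of Stein and Weiss \cite{SW} shows that one corner generates infinitely many others. This is impossible, since the total mass is one. As in \cite{GLWZ,LOS}, the degenerate components of the gradient are controlled by the distance from the barrier.

\subsection{Plan of the paper}
Section \ref{s2} contains the approximation and the scaling. Sections \ref{s3} and \ref{s4} treat blow-up sequences under \eqref{G}, and Section \ref{s5} treats them under \eqref{K}. The two theorems are proved in Section \ref{s6}, and the Kato inequality in Appendix \ref{app}.

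\section{Preliminaries}\label{s2}
We fix $\gamma>N$, write $Q_r=(-r,r)^N$, and denote the canonical basis by $\mathbf e_1,\dots,\mathbf e_N$. We set
\[
\mathfrak a_p(\varepsilon,\tau)=\partial_\tau^2\Big(\frac1p(\varepsilon^2+\tau^2)^{p/2}\Big)=(\varepsilon^2+\tau^2)^{\frac{p-4}2}\big(\varepsilon^2+(p-1)\tau^2\big).
\]
This function is homogeneous of degree $p-2$, and its ratio to $|(\varepsilon,\tau)|^{p-2}$ lies between $1$ and $p-1$.

\subsection{Regularized problems}
The following is contained in \cite[Lemmas 2.4 and 2.6]{BBL}, which hold for arbitrary exponents. The parameter called $\varepsilon$ there is our $\varepsilon^2$.

\begin{lm}\label{approx}
Let $U$ be a bounded local minimizer, $B_{2R}\Subset\Omega$ and $M=\|U\|_{L^\infty(B_{2R})}$. For small $\varepsilon\in(0,1]$ there are $u^\varepsilon,f_\varepsilon\in C^\infty(\overline{B_R})$ with
\begin{equation}\label{reg}
\sum_{i=1}^N\mathfrak a_{p_i}(\varepsilon,u^\varepsilon_{x_i})\,u^\varepsilon_{x_ix_i}=f_\varepsilon,\qquad |u^\varepsilon|\le M+1,\qquad \|f_\varepsilon\|_{L^\gamma(B_R)}\le\|f\|_{L^\gamma(B_{2R})},
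\end{equation}
and $u^\varepsilon\to U$ in $W^{1,1}(B_R)$ as $\varepsilon\to0$.
\end{lm}

\subsection{Normalized equations}
A {\it normalized equation} is an equation
\begin{equation}\label{norm}
\sum_{i=1}^N\big(\beta_i(u_{x_i})\big)_{x_i}=f,\qquad \beta_i(t)=\int_0^ta_i(\tau)\,d\tau,\qquad a_i(t)=\mathfrak a_{p_i}(\varepsilon_i,b_i+s_it),
\end{equation}
where $\varepsilon_i,s_i\ge0$ and $\varepsilon_i^2+b_i^2+s_i^2=1$. It is {\it regular} if every $\varepsilon_i$ is positive. Consider
\[
\phi_i(z,t)=t^2(\varepsilon^2+z_i^2+t^2)^{\frac{p_i-2}2},\qquad z\in\R^N,\ t\ge0.
\]
We have $1\le t\,\partial_t\phi_i/\phi_i\le\overline p:=\max\{2,p_N\}$. Hence, for $\Lambda>0$, the equation $\phi_i(z,t)=\Lambda$ has a unique solution $t_i=t_i(z,\Lambda)$, and
\begin{equation}\label{ti}
\sigma\,t_i(z,\Lambda)\le t_i(z,\sigma\Lambda)\le\sigma^{1/\overline p}\,t_i(z,\Lambda),\qquad 0<\sigma\le1.
\end{equation}
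Given $x_0\in B_R$ and $h>0$, set
\begin{equation}\label{scal}
\widetilde u(y)=\frac{u^\varepsilon(x)-z\cdot x}h,\qquad x_i=x_{0,i}+\frac h{t_i}\,y_i .
\end{equation}
Then $\widetilde u_{y_i}=(u^\varepsilon_{x_i}-z_i)/t_i$. By homogeneity, $\widetilde u$ solves the regular normalized equation with parameters proportional to $(\varepsilon,z_i,t_i)$ and with right-hand side $\widetilde f=hf_\varepsilon/\Lambda$. If the image of $Q_1$ lies in $B_R$, then
\begin{equation}\label{scalf}
\|\widetilde f\|_{L^\gamma(Q_1)}\le h^{1-N/\gamma}\,\Lambda^{-1}\,(t_1\cdots t_N)^{1/\gamma}\,\|f\|_{L^\gamma(B_{2R})}.
\end{equation}

\begin{defi}
A {\it blow-up sequence} is a sequence of smooth solutions $u^k$ of regular normalized equations in $Q_{R_k}$, with data $a_i^k,\beta_i^k,f^k$, such that
\[
R_k\to\infty,\qquad |u^k_{x_i}|\le1,\qquad\|f^k\|_{L^\gamma(Q_{R_k})}\to0,
\]
and the parameters $(\varepsilon^k_i,b^k_i,s^k_i)$ converge. We drop the index $k$ for the limit parameters and for the corresponding functions $a_i,\beta_i$.
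\end{defi}

\subsection{Gaussian tools}
Let $\g$ be a standard Gaussian vector in $\R^N$, and let $P_tF(x)=\E\,F(x+\sqrt t\,\g)$, so that $\partial_tP_t=\frac12\Delta P_t$. For $F$ bounded we have
\begin{equation}\label{heat}
|\nabla P_tF|\le t^{-1/2}\|F\|_\infty,\qquad D^2P_tF(x)=t^{-1}\,\E\big[F(x+\sqrt t\,\g)(\g\otimes\g-{\rm Id})\big].
\end{equation}
The {\it Gaussian width} of a compact set $K$ is $w(K)=\E\max_{\xi\in K}\xi\cdot\g$. We use three classical facts.
\begin{itemize}
\item The logarithmic Sobolev inequality \cite{Gr}: if a probability measure $\nu$ has density $e^\psi$ with respect to a Gaussian measure of covariance $t\,{\rm Id}$, then $\int\psi\,d\nu\le\frac t2\int|\nabla\psi|^2d\nu$.
\item Its consequence, the Poincar\'e inequality: ${\rm Var}\,F(\g)\le({\rm Lip}\,F)^2$.
\item The Sudakov--Fernique inequality \cite[Theorem 7.2.11]{Ve}, in this form: if $e:K\to\R^N$ is $L$-Lipschitz, then $w(e(K))\le L\,w(K)$.
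\end{itemize}

\section{Caccioppoli--type inequalities: singular growth}\label{s3}
In this section we assume $2-\delta\le p_i\le2$ for every $i$, with $\delta\le1/8$.

\begin{lm}[Splitting]\label{split}
Let $0<r\le1/8$. For a normalized equation we have $a_i\ge3/4$ on $[-1,1]$. On this interval we can write
\[
\beta_i(t)=t+e_i(t)+\widehat\beta_i(t),\qquad\mbox{with }\ {\rm Lip}\,e_i\le r^{-\delta}-1,\quad |\widehat\beta_i|\le8\sqrt r .
\]
\end{lm}
\begin{proof}
Let $\varrho(t)=|(\varepsilon_i,b_i+s_it)|\le\sqrt2$. Then $a_i\ge(1-\delta)2^{-\delta/2}\ge1-2\delta$. Let $e_i$ and $\widehat\beta_i$ be the primitives, vanishing at $0$, of $(a_i-1)1_{\{\varrho\ge r\}}$ and $(a_i-1)1_{\{\varrho<r\}}$. The bound on $e_i$ follows from $a_i\le\varrho^{p_i-2}$ and $2\delta\le r^{-\delta}-1$. If $\varrho<r$ somewhere in $[-1,1]$, then $1\le(r+s_i)^2+s_i^2$, so that $s_i\ge1/2$. Therefore $|\widehat\beta_i|\le\int_{\{\varrho<r\}}|b_i+s_it|^{-1/2}dt\le8\sqrt r$.
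\end{proof}

\begin{lm}[Compactness]\label{comp}
Let $u^k$ be a blow-up sequence. Up to a subsequence, $\nabla u^k\to\nabla u$ almost everywhere and weakly in $W^{1,2}_{\rm loc}(\R^N)$, where $u$ solves $\sum_i(\beta_i(u_{x_i}))_{x_i}=0$ in $\R^N$. Moreover,
\[
\limsup_{k\to\infty}\,\osc_{Q_1}u^k_{x_j}\le\operatorname*{ess\,osc}_{\R^N}u_{x_j},\qquad j=1,\dots,N.
\]
\end{lm}
\begin{proof}
For $y\in\R^N$ write $\partial_y=y\cdot\nabla$ and $v=\partial_yu^k$. Differentiating the equation gives
\begin{equation}\label{diff}
\sum_i\big(a^k_i(u^k_{x_i})\,v_{x_i}\big)_{x_i}=\partial_yf^k,\qquad\mbox{where }\ a^k_i(u^k_{x_i})\,v_{x_i}=\partial_y\big(\beta^k_i(u^k_{x_i})\big).
\end{equation}
Take $y=\pm\mathbf e_j$ and test with $(v-\ell)_+\eta^2$, where $|\ell|\le2$ and $\eta$ is a cut-off function. Integrate $\partial_y$ by parts in the terms containing $\nabla\eta$ or $f^k$. Since $\beta_i^k$ and $v$ are bounded and $a_i^k\ge3/4$, Young's inequality gives
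\[
\int|\nabla(v-\ell)_+|^2\eta^2\,dx\le C\int_{\{v>\ell\}}\big(|\nabla\eta|^2+|D^2\eta|+|f^k|^2\eta^2\big)\,dx .
\]
With $\ell=-2$ we get a bound in $W^{1,2}_{\rm loc}$. Since $\beta_i^k\to\beta_i$ uniformly on $[-1,1]$, the first assertion follows.

Now let $\ell=\operatorname{ess\,sup}\partial_yu$ and $0<\sigma<1/2$. Let $Y_n$ be the measure of $Q_{1+2^{-n}}\cap\{v>\ell+(2-2^{-n})\sigma\}$. The last estimate and Sobolev's inequality give $Y_{n+1}\le C_\sigma16^nY_n^{1+2/N-2/\gamma}$. As $k\to\infty$ we have $Y_0\to0$. Hence $Y_n\to0$ for each large $k$, that is, $v\le\ell+2\sigma$ in $Q_1$.
\end{proof}

For this limit $u$, and for $x,y\in\R^N$ and $t>0$, we set
\[
\Psi_y(x,t)=\log P_t\big(e^{\,y\cdot\nabla u}\big)(x).
\]
We denote by $\nu=\nu_{y,x,t}$ the probability measure with density $e^{\,y\cdot\nabla u-\Psi_y(x,t)}$ with respect to the law of $x+\sqrt t\,\g$.

\begin{prop}[Caccioppoli inequality with Gaussian weights]\label{gauss}
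Let
\[
\kappa(\rho)=\Big((N+\rho)^{6\delta}-1+\frac8N\Big)^2+\frac8N .
\]
Then, with $v=y\cdot\nabla u$ and $\kappa=\kappa(|y|)$,
\begin{equation}\label{cacc}
\frac t2\int|\nabla v|^2\,d\nu\le2(1+\kappa)\,t\,\partial_t\Psi_y+2\kappa N .
\end{equation}
\end{prop}
\begin{proof}
Let $\phi=\eta^2$ with $\eta\in C^\infty_0(\R^N)$. For the moment let $v=\partial_yu^k$, and test \eqref{diff} with $e^v\phi$. This gives
\[
\frac34\int|\nabla v|^2e^v\phi\le-\sum_i\int\partial_y\big(\beta_i^k(u^k_{x_i})\big)\,e^v\phi_{x_i}+\int f^k\,\partial_y(e^v\phi).
\]
The last integral tends to $0$ by Lemma \ref{comp}. Split $\beta_i^k$ by Lemma \ref{split}, with $r=(N+|y|)^{-6}$. The linear part contributes exactly $\int e^v\Delta\phi$. The Lipschitz part contributes at most $(r^{-\delta}-1)\int e^v|\nabla v||\nabla\phi|$. In the third part we integrate $\partial_y$ by parts. Since $8\sqrt{Nr}\,|y|\le8/N$, it contributes at most
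\[
\frac8N\int e^v\big(|\nabla v||\nabla\phi|+\|D^2\phi\|\big),
\]
where $\|\cdot\|$ is the operator norm. We apply Young's inequality and let $k\to\infty$. For $v=\partial_yu$ we obtain
\[
\frac12\int|\nabla v|^2e^v\phi\le\int e^v\Big[\Delta\phi+\Big(r^{-\delta}-1+\frac8N\Big)^2\frac{|\nabla\phi|^2}\phi+\frac8N\|D^2\phi\|\Big].
\]
As $v$ is bounded, a cut-off argument allows us to take for $\phi$ the density of $x+\sqrt t\,\g$. Then $\Delta\phi=2\partial_t\phi$, and both $|\nabla\phi|^2/\phi$ and $\|D^2\phi\|$ are at most $\Delta\phi+2N\phi/t$. Multiplying by $t\,e^{-\Psi_y}$ gives \eqref{cacc}.
\end{proof}

\section{Uniform oscillation bound: singular growth}\label{s4}

\begin{prop}\label{propG}
There are absolute constants $N_0$ and $c_0>0$ such that, if $N\ge N_0$ and \eqref{G} holds, every blow-up sequence satisfies $\limsup_k\osc_{Q_1}u^k_{x_j}\le1/10$ for all $j$.
\end{prop}

Throughout this section $C$ denotes an {\it absolute} constant. We assume $N\ge3$ and $c_0\le1/48$, and we set
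\[
\delta=c_0\,N^{-1/4}(\log N)^{-3/2},\qquad\delta_0=\delta\log N\le c_0 .
\]
Let $u$ be as in Lemma \ref{comp}, and let $K\subset[-1,1]^N$ be the essential range of $\nabla u$. Set $h(y)=\max_{\xi\in K}y\cdot\xi$ and $D=\operatorname{diam}K$. It suffices to prove $D\le1/10$, so we assume $D>1/10$.

\begin{lm}[Mean value inequality]\label{mean}
There is an absolute constant $C_0\ge1$ such that, with $q=C_0(1+N\delta_0^2)$,
\[
h(y)\le\liminf_{t\to\infty}\Psi_y(0,t)+q,\qquad\mbox{for }|y|\le N^2.
\]
\end{lm}
\begin{proof}
Fix $x$ and $t_0>0$. For $\lambda\ge1$, define $t(\lambda)$ by
\[
\lambda\,t'=-2\big(1+\kappa(\lambda|y|)\big)\,t,\qquad t(1)=t_0,
\]
and put $H(\lambda)=\lambda^{-1}\Psi_{\lambda y}(x,t(\lambda))$. With $\nu=\nu_{\lambda y,x,t(\lambda)}$ and $\kappa=\kappa(\lambda|y|)$, we have
\[
\lambda^2H'(\lambda)=\int\big(\lambda\,y\cdot\nabla u-\Psi_{\lambda y}\big)\,d\nu-2(1+\kappa)\,t\,\partial_t\Psi_{\lambda y}\le2\kappa N,
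\]
by the logarithmic Sobolev inequality and \eqref{cacc}. For $|y|\le N^2$,
\begin{equation}\label{kap}
(N+\lambda|y|)^{6\delta}-1\le6\,\delta\log(\lambda N^3)\,(\lambda N^3)^{6\delta}\le C\,\delta_0\,\lambda^{1/4}.
\end{equation}
Hence $\int_1^\infty2\kappa N\lambda^{-2}d\lambda\le q$, and so $H(\lambda)\le H(1)+q$.

By Jensen's inequality, $H(\lambda)\ge P_{t(\lambda)}(y\cdot\nabla u)(x)$. Also $t(\lambda)\to0$ as $\lambda\to\infty$. Thus, at every Lebesgue point $x$ of $\nabla u$,
\[
y\cdot\nabla u(x)\le\Psi_y(x,t_0)+q .
\]
By \eqref{heat}, $\Psi_y(x,t_0)-\Psi_y(0,t_0)\to0$ as $t_0\to\infty$. We let $t_0\to\infty$ and then take the supremum over $x$.
\end{proof}

Note that $q\le CN$. For $N_0$ large we therefore have $\sqrt{qN}/D\le N^2$ and $8q/D\le N^2$.

\begin{lm}[Width of the range of the gradient]\label{width}
We have $w(K)\le\frac32\sqrt q\,D$.
\end{lm}
\begin{proof}
Let $\lambda=\sqrt q/D$, and let $y$ be uniformly distributed on the sphere of radius $\lambda\sqrt N$. The even moments of a linear function of $y$ are bounded by those of the same function of $\lambda\g$. Hence, for $\xi,z\in K$,
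\[
\E\,e^{\,y\cdot(\xi-z)}\le e^{\lambda^2D^2/2}=e^{q/2}.
\]
Fix $z\in K$. By Jensen's inequality, $\E\,\Psi_y(0,t)=\E[\Psi_y(0,t)-y\cdot z]\le q/2$. Lemma \ref{mean} and Fatou's lemma give $\E\,h(y)\le3q/2$. Finally, $h$ is $1$-homogeneous and $\E|\g|\le\sqrt N$, so that $w(K)\le\E\,h(y)/\lambda$.
\end{proof}

\begin{lm}[Drift of the averages]\label{drift}
Let $\mathcal M=\delta_0\sqrt q\,D+N^{-2}$. For every unit vector $\theta$ and all $0<s<T$,
\[
\|P_s\partial_\theta u-P_T\partial_\theta u\|_\infty\le C\,\mathcal M\,\log(T/s).
\]
\end{lm}
\begin{proof}
Apply Lemma \ref{split} to the limit equation, with $r=N^{-6}$. Fix $z\in K$ and set $e(\xi)=(e_i(\xi_i)-e_i(z_i))_i$. This map is $C\delta_0$-Lipschitz, and
\[
\Delta u=-\dv Z,\qquad |Z-e(\nabla u)|\le8N^{-5/2}.
\]
In particular $|Z|\le C\mathcal M$. The random variables $\max_{\xi\in K}\pm e(\xi)\cdot\g$ are non-negative. By the Sudakov--Fernique inequality, their mean is at most $C\delta_0\,w(K)$. By the Poincar\'e inequality, their variance is at most $(C\delta_0D)^2$. Lemma \ref{width} thus gives, for all $x$ and $\tau>0$,
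\[
\big(\E\,|Z(x+\sqrt\tau\,\g)\cdot\g|^2\big)^{1/2}\le\Big(\E\max_{\xi\in K}|e(\xi)\cdot\g|^2\Big)^{1/2}+8N^{-2}\le C\mathcal M .
\]
By \eqref{heat}, with $Z$ evaluated at $x+\sqrt\tau\,\g$,
\[
\partial_\tau P_\tau\partial_\theta u(x)=-\frac12\,\partial_\theta\dv P_\tau Z(x)=-\frac1{2\tau}\,\E\big[(Z\cdot\g)(\theta\cdot\g)-Z\cdot\theta\big].
\]
The absolute value of this quantity is at most $C\mathcal M/\tau$. We integrate from $s$ to $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propG}]
Let $\theta$ be a unit vector, and set $y=(8q/D)\,\theta$ and $\nu=\nu_{y,0,t}$. By Lemma \ref{mean}, we have $\Psi_y(0,t)\ge h(y)-2q$ for all large $t$. Relative entropy is non-negative, so $\int y\cdot\nabla u\,d\nu\ge\Psi_y(0,t)$. It follows that
\begin{equation}\label{top}
\int\partial_\theta u\,d\nu\ge h(\theta)-\frac D4 .
\end{equation}
Moreover, $\nu$ is at most $e^{2q}$ times the law of $\sqrt t\,\g$. Thus $\int e^{|x|^2/4t}d\nu\le e^{2q}\,2^{N/2}$, and Jensen's inequality yields
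\[
N+2t\,\partial_t\Psi_y(0,t)=\frac1t\int|x|^2\,d\nu\le CN .
\]
By \eqref{cacc} and \eqref{kap} we get $t\int|\nabla(y\cdot\nabla u)|^2d\nu\le CN$. The Lebesgue density $\rho$ of $\nu$ satisfies $\nabla\rho=(\nabla(y\cdot\nabla u)-x/t)\rho$, and therefore $\|\nabla\rho\|_{L^1}\le C\sqrt{N/t}$.

Take $s=N^{-6}t$ and $T=N^6t$. Since $|\nabla u|\le\sqrt N$, we have $|u-P_su|\le N\sqrt s$. An integration by parts and \eqref{heat} give, respectively,
\[
\Big|\int\partial_\theta(u-P_su)\,d\nu\Big|\le\frac CN,\qquad\int\big|P_T\partial_\theta u-P_T\partial_\theta u(0)\big|\,d\nu\le\frac CN .
\]
Combining these with \eqref{top} and Lemma \ref{drift}, we find that for all large $t$
\[
h(\theta)\le P_T\partial_\theta u(0)+\frac D4+C\,\delta_0\sqrt q\,D\log N+\frac CN .
\]
Choose $\theta$ with $h(\theta)+h(-\theta)=D$, and add the inequalities for $\theta$ and $-\theta$. The terms containing $P_T$ cancel. By the choice of $\delta$,
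\[
\delta_0\sqrt q\,\log N\le C\big(\delta_0+\delta_0^2\sqrt N\big)\log N\le C\,c_0 .
\]
Hence $D\le(1/2+Cc_0)D+C/N$. For $c_0$ small and $N_0$ large, this contradicts $D>1/10$.
\end{proof}

\section{Uniform oscillation bound: general growth}\label{s5}

\begin{prop}\label{propK}
Under \eqref{K}, every blow-up sequence satisfies $\osc_{Q_1}\nabla u^k\to0$.
\end{prop}

The proof is by contradiction and takes the whole section.

\subsection{The limit set}
Suppose that $\osc_{Q_1}\nabla u^k$ stays away from $0$ along a subsequence. We may assume that $\nabla u^k(\overline{Q_l})\to\Gamma_l$ in the Hausdorff distance, for every $l\in\mathbb N$. The set $\Gamma=\overline{\bigcup_l\Gamma_l}$ is compact, connected, and not a point.

For $n\in\mathbb N$, choose $k_n\ge n$ so large that $\|f^{k_n}\|_{L^\gamma}\le n^{-2}$ and that $\nabla u^{k_n}(\overline{Q_l})$ is within $1/n$ of $\Gamma_l$ for all $l\le n^2$. Then $u^{k_n}(nx)/n$ is again a blow-up sequence. We rename it $u^k$, so that
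\begin{equation}\label{stat}
\nabla u^k(\overline{Q_r})\to\Gamma\qquad\mbox{for every }r>0.
\end{equation}

Call an index $i$ {\it critical} if $\varepsilon_i=0<s_i$. For the other indices, $a_i$ is smooth and positive, and $a_i^k\to a_i$ locally uniformly. For each critical $i$, we add $(b_i^k/s_i^k)\,x_i$ to $u^k$. This translates $\Gamma$, and it reduces us to $b_i^k=0$. Let $g_i^k$ and $g_i$ be the second primitives of $a_i^k$ and $a_i$ which vanish at $0$ together with their derivatives. For critical $i$ we have $g_i(t)=s_i^{p_i-2}|t|^{p_i}/p_i$. We set
\[
I(\xi)=\{i\mbox{ critical}:\ \xi_i=0\},\qquad I_0=\bigcap_{\xi\in\Gamma}I(\xi).
\]

\subsection{Touching points}
Let $I$ be a set of critical indices. Define $\Theta_I:\R^N\to\R^N$ by $\Theta_I(\xi)_i=g_i(\xi_i)$ for $i\in I$, and $\Theta_I(\xi)_i=\xi_i$ otherwise. A {\it test function at $z$} is a function which near $z$ has the form $\Phi=\Psi\circ\Theta_I$, with $\Psi$ smooth and $I\supset I(z)$. With $A={\rm diag}(a_i(\xi_i))$, we put
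\[
n_\Phi=A^{-1/2}\nabla\Phi,\qquad M_\Phi=A^{-1/2}D^2\Phi\,A^{-1/2}.
\]
Let $\vartheta_i=g_i'/\sqrt{a_i}=\pm\sqrt{p_i'\,g_i}$ for $i\in I$, and $\vartheta_i=1/\sqrt{a_i}$ otherwise. Then
\[
(n_\Phi)_i=\vartheta_i\,\partial_i\Psi,\qquad (M_\Phi)_{ij}=\vartheta_i\vartheta_j\,\partial_{ij}\Psi+\delta_{ij}\,1_I(i)\,\partial_i\Psi .
\]
Thus $n_\Phi$ and $M_\Phi$ extend continuously to a neighborhood of $z$. We define $\Phi^k,n^k,M^k$ in the same way, from $g_i^k$, $a_i^k$ and the same $\Psi$. They converge to $\Phi,n_\Phi,M_\Phi$ uniformly near $z$. Indeed, for $i\in I$ the functions $\vartheta_i^k$ converge locally uniformly away from $0$, and $|\vartheta_i^k(t)|\le C\,|(\varepsilon_i^k,t)|^{p_i/2}$.

We say that $\Phi$ is {\it admissible} at $z$ if $\tr(M_\Phi(z)S^2)\ge0$ for every symmetric traceless matrix $S\neq0$. It is {\it strictly admissible} if the inequality is strict. A {\it touching point} is a point $z\in\Gamma$ at which a strictly admissible test function has a local maximum relative to $\Gamma$.

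Let $l$ be the first index such that $\xi_l\not\equiv0$ on $\Gamma$. For a suitable sign and small $\sigma>0$, the function $\pm\xi_l+\sigma\sum_ig_i(\xi_i)$ attains its maximum over $\Gamma$ at a point $z$ with $z_l\ne0$. There it is a test function with $M=\sigma\,{\rm Id}$. So $z$ is a touching point and $I(z)\setminus I_0\subset\{l+1,\dots,N\}$. By \eqref{K},
\[
\sum_{i\in I(z)\setminus I_0}\omega_i<1 .
\]
Among the touching points with this last property, we fix $z^*$ with $\#I(z^*)$ minimal. From now on,
\[
I=I(z^*),\qquad J=\{1,\dots,N\}\setminus I\ne\emptyset,\qquad E={\rm span}\{\mathbf e_j:j\in J\},\qquad\omega=\sum_{i\in I\setminus I_0}\omega_i<1 .
\]
Let $\mathcal U$ be a small open ball around $z^*$, on whose closure $I(\xi)\subset I$. By minimality,
\begin{equation}\label{min}
\mbox{every touching point in $\mathcal U$ belongs to $E$.}
\end{equation}
Choose weights $d_i>0$ with $\sum_id_i=1$ and $d_i>\omega_i$ for $i\in I\setminus I_0$. Define
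\[
G(\xi)=\sum_{i\in I}\frac{g_i(\xi_i)}{d_i}+\sum_{j\in J}\frac{a_j(z_j^*)\,\xi_j^2}{2d_j},\qquad\cN=\sqrt G .
\]
On $E$, the function $\cN$ is a Euclidean norm.

\begin{lm}\label{kato}
If $\mathcal U$ is small enough, there is $\beta\in(0,1)$ with the following property. For every $y\in E$, the functions $\cN(\cdot-y)$ and $\cN(\cdot-y)^\beta$ are admissible at each point of $(\Gamma\cap\mathcal U)\setminus\{y\}$.
\end{lm}
\begin{proof}
Write $G$ for $G(\cdot-y)$ and $G_i$ for its $i$-th summand. Let $\pi_j=a_j(z_j^*)/a_j(\xi_j)$ for $j\in J$, and $\pi_i=1$ for $i\in I$. Then $M_G={\rm diag}(\pi_i/d_i)$. Moreover, $d_i(n_G)_i^2$ equals $p_i'G_i$ for $i\in I$ and $2\pi_iG_i$ for $i\in J$.

For $i\in I\setminus I_0$ we have $(1-d_i)p_i'<2$. For $i\in I_0$ we have $G_i=0$ on $\Gamma$. Finally, the $\pi_j$ are as close to $1$ as we wish. By Lemma \ref{alg}, there is $\sigma\in(1/2,1)$ such that, on $\Gamma\cap\mathcal U$,
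\[
|S\,n_G|^2\le2\sigma\,G\,\tr(M_GS^2)
\]
for all symmetric traceless $S$. The matrix associated with $G^{b/2}$ is a positive multiple of $M_G-(1-b/2)\,n_G\otimes n_G/G$. Hence $G^{b/2}$ is admissible for $\beta:=2-1/\sigma\le b\le1$.
\end{proof}

In the rest of the section, constants may depend on $N,\mathbf p,\gamma$ and on all the objects fixed so far.

\begin{defi}
Let $\varrho>0$ and $L\ge1$. A {\it $(\varrho,L)$-pair} consists of a non-empty compact set $K\subset\Gamma\cap\mathcal U$ and a function $\Phi=\Psi\circ\Theta_I$, with $\Psi$ smooth near $\Theta_I(K)$, such that:
\begin{enumerate}
\item $K\subset\{\cN(\cdot-y)\le\varrho\}$ for some $y\in E$;
\item $\Phi$ is strictly admissible at every point of $K$;
\item on $\Theta_I(K)$ we have $|\partial_i\Psi|\le L/\varrho$ for $i\in I$, and $|\partial_j\Psi|\le L$ for $j\in J$;
\item $\Phi<\max_K\Phi-\varrho/L$ on the boundary of $K$ relative to $\Gamma$.
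\end{enumerate}
\end{defi}

For $\mu>0$, let $Q^\mu=\prod_i(-r_i,r_i)$, where $r_i=\mu^{1-2/p_i}$ for $i\in I$ and $r_j=1$ for $j\in J$. Consider the images under $\nabla u^k$ of the normalized Lebesgue measure on $Q^\mu$. We fix a weak limit point $\m_\mu$ of these measures. It is a probability measure on $\Gamma$.

\subsection{A De Giorgi lemma}

\begin{lm}[Mass of a cap]\label{dens}
Let $(K,\Phi)$ be a $(\varrho,L)$-pair, and let $K_\mu=\{\xi\in K:\Phi(\xi)\ge\max_K\Phi-\mu\}$. There are $c=c(L)>0$ and $\mu_0>0$, the latter depending only on $\varrho$, $L$ and $M_\Phi|_K$, with the following property. Let $\mu\le\mu_0$ and $0<\lambda\le1$, and suppose that on $K_\mu$
\[
\sqrt{g_i(\xi_i)}\le L\mu/\lambda\quad\mbox{for }i\in I,\qquad\sqrt{g_i(\xi_i)}\le L\mu\quad\mbox{for }i\in I\mbox{ with }p_i>2 .
\]
Then $\m_\mu(K_\mu)\ge c\,\lambda^\omega$.
\end{lm}

\begin{proof}
{\it Step 1: setting.} By compactness, there is $\Lambda\ge1$ such that every matrix $M$ close to $M_\Phi(K)$ satisfies
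\begin{equation}\label{coer}
|M|\le\Lambda,\qquad\tr(MS^2)\ge\Lambda^{-1}|S|^2-\Lambda(\tr S)^2\quad\mbox{for all symmetric }S.
\end{equation}
Here $|\cdot|$ is the Hilbert--Schmidt norm. We take $\mu_0=\min\{\Lambda^{-3},\varrho/L\}$. The constants $c,C$ below depend on $L$, but not on $\varrho,\Lambda,\mu,\lambda$. Since $\sqrt{g_i}\le\varrho$ on $K$ for $i\in I$, we may increase $\lambda$ and assume $\mu/\lambda\le\varrho$.

Let $\mu_i=\mu/\lambda$ if $i\in I\setminus I_0$ and $p_i\le2$, and let $\mu_i=\mu$ for the other $i\in I$. Put $\rho_i=\mu_i^{1-2/p_i}$ for $i\in I$, and $\rho_j=1$ for $j\in J$. Then
\[
\rho_i\le r_i,\qquad\prod_i\rho_i=\lambda^\omega\prod_ir_i .
\]
Let $m=\max_K\Phi$. Take a small open neighborhood $O$ of $K_\mu$ with $\overline O\cap\Gamma\subset K$. Then take $k$ large, and write $u=u^k$ and $f=f^k$. On $Q^\mu$ we define
\[
V=\mu^{-1}\big(\Phi^k(\nabla u)-m+\mu\big)_+\,1_O(\nabla u).
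\]
We have $\Phi<m-\mu$ on $\Gamma\cap\partial O$. Hence, by \eqref{stat}, $V$ is Lipschitz, $V\le2$, and $V>1/2$ somewhere in $\frac12Q^\mu$.

On $\{V>0\}$ we write $a_i=a_i^k(u_{x_i})$, $X=\nabla\Phi^k(\nabla u)$, $M=M^k(\nabla u)$ and $S_{ij}=\sqrt{a_ia_j}\,u_{x_ix_j}$. There \eqref{coer} holds, and $|u_{x_i}|\le C\mu_i^{2/p_i}$ for $i\in I$. From (3) and $\mu_i\le\varrho$ we get
\begin{equation}\label{X}
|X_i|\le C\rho_i,\qquad|X_i|\le C\sqrt{a_i}.
\end{equation}
Let $I_-=\{i\in I:p_i<2\}$ and $I_+=\{i\in I:p_i>2\}$. We also have $a_i\le Cr_i^2$ for $i\notin I_-$, and $a_i\ge c\rho_i^2$ for $i\notin I_+$. The equation and its derivatives give
\begin{equation}\label{ids}
\tr S=f,\quad\ \dv X=\tr(MS),\quad\ \mu V_{x_i}=X\cdot\nabla u_{x_i},\quad\ \mu\sum_i(a_iV_{x_i})_{x_i}=\tr(MS^2)+X\cdot\nabla f .
\end{equation}

{\it Step 2: Caccioppoli inequality.} Let $W=(V-\ell)_+$ with $\ell>0$. Let $\eta\in C_0^\infty(Q^\mu)$ satisfy $0\le\eta\le1$, $|\eta_{x_i}|\le B/r_i$ and $|\eta_{x_ix_j}|\le B^2/(r_ir_j)$, where $B\ge1$. Set
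\[
\mathcal A=\{W\eta>0\},\qquad\mathcal D^2=\sum_ia_iW_{x_i}^2+\frac{W|S|^2}{\Lambda\mu}.
\]
By \eqref{X}, \eqref{ids} and $\Lambda^3\mu\le1$,
\begin{equation}\label{div}
|\dv(WX)|\le|X\cdot\nabla W|+\Lambda W|S|\le C\,\mathcal D .
\end{equation}
Testing the last equation in \eqref{ids} with $W\eta^2/\mu$, we obtain
\[
\int\mathcal D^2\eta^2\le-2\sum_i\int a_iV_{x_i}W\eta\,\eta_{x_i}+\frac1\mu\int f\dv(WX\eta^2)+\frac{2\Lambda}\mu\int_{\mathcal A}f^2 .
\]
We claim that each term of the sum is at most $C\int_{\mathcal A}(B\mathcal D\eta+B^2)$ in absolute value. This is clear for $i\notin I_-$. For $i\in I_-$, let $\tau_i=\mu^{2/p_i}$, and denote by $T_\tau$ the truncation at $\pm\tau$. On $\{|u_{x_i}|\ge\tau_i\}$ we still have $a_i\le Cr_i^2$. For the remaining part, almost everywhere in $\mathcal A$,
\[
1_{\{|u_{x_i}|<\tau_i\}}\,a_iV_{x_i}=X\cdot\nabla\chi,\qquad\mbox{where }\ \chi=\mu^{-1}(g_i^k)'(T_{\tau_i}u_{x_i}),\quad|\chi|\le Cr_i .
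\]
After an integration by parts, this part is bounded by $Cr_i\int|\dv(WX\eta\,\eta_{x_i})|$. The claim follows from \eqref{X} and \eqref{div}. Young's inequality now gives
\[
\int\mathcal D^2\eta^2\le CB^2|\mathcal A|+C_{\Lambda,\mu}\,\|f\|_{L^\gamma}^2\,|\mathcal A|^{1-2/\gamma}.
\]
We pass to the variables $y_i=x_i/\rho_i$. In these variables, let $Y$ be the measure of $\mathcal A$ and $\|\cdot\|$ the $L^2$ norm. For $k$ large, independently of $\ell$ and $\eta$, we get
\begin{equation}\label{en}
\|\mathcal D\eta\|\le CB\,Y^{1/2-1/\gamma},\qquad\mbox{provided }Y\le1 .
\end{equation}

{\it Step 3: gain of integrability.} Let $\varphi=W^2\eta^2$. We claim that, for all $i$ and all $\sigma\in(0,1]$,
\begin{equation}\label{dec}
\varphi_{y_i}=F_i+\dv_yZ_i,\qquad\|F_i\|\le CB\,\sigma^{-p_N}Y^{1/2-1/\gamma},\qquad\|Z_i\|\le C\sigma\,Y^{1/2}.
\end{equation}
We have $|\varphi_{y_i}-2\rho_iV_{x_i}W\eta^2|\le CB\,1_{\mathcal A}$. For $i\notin I_+$, the claim follows from \eqref{en} with $Z_i=0$. Let $i\in I_+$ and $\tau_i=\mu^{2/p_i}$. On $\{|u_{x_i}|\ge\sigma\tau_i\}$ we have $a_i\ge c\,\sigma^{p_i-2}\rho_i^2$, so this part can be put in $F_i$. For the remaining part,
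\[
1_{\{|u_{x_i}|<\sigma\tau_i\}}\,\rho_iV_{x_i}=X\cdot\nabla\chi,\qquad\mbox{where }\ \chi=\tau_i^{-1}\,T_{\sigma\tau_i}u_{x_i},\quad|\chi|\le\sigma .
\]
We write $W\eta^2X\cdot\nabla\chi=\dv_x(\chi W\eta^2X)-\chi\dv_x(W\eta^2X)$. By \eqref{X}, \eqref{div} and \eqref{en}, we get \eqref{dec} with $(Z_i)_j=2\chi W\eta^2X_j/\rho_j$.

Let $\varphi_t$ be the mollification of $\varphi$ at scale $t$ in the variables $y$. Then $\partial_t\varphi_t$ is a sum of convolutions of the $\varphi_{y_i}$ with fixed smooth kernels rescaled to size $t$. For $t\le Y^{1/\gamma}$, we use \eqref{dec} with $\sigma=(tY^{-1/\gamma})^b$ and $b=1/(1+p_N)$. This gives $\|\partial_t\varphi_t\|\le CB\,Y^{1/2}\sigma/t$, and hence
\[
\|\varphi\|\le\|\varphi-\varphi_t\|+\|\varphi_t\|\le CB\,(tY^{-1/\gamma})^b\,Y^{1/2}+C\,t^{-N/2}\,Y .
\]
Choose $t=Y^\iota$ with $1/\gamma<\iota<1/N$. We obtain $\|\varphi\|^2\le CB^2Y^{1+\varkappa}$ for some $\varkappa=\varkappa(N,\gamma,p_N)>0$.

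{\it Step 4: iteration.} Let $Y_n$ be the measure, in the variables $y$, of
\[
\big(\tfrac12+2^{-n-1}\big)Q^\mu\cap\big\{V>\tfrac12-2^{-n-2}\big\}.
\]
Step 3 gives $Y_{n+1}\le C\,64^nY_n^{1+\varkappa}$ as long as $Y_n\le1$. If $Y_0$ were smaller than a suitable $c>0$, we would get $V\le1/2$ in $\frac12Q^\mu$, which is false. Therefore
\[
|Q^\mu\cap\{\nabla u^k\in O\}|\ge c\prod_i\rho_i\ge c\,\lambda^\omega|Q^\mu|
\]
for all large $k$. Thus $\m_\mu(\overline O)\ge c\lambda^\omega$, and we let $O$ shrink to $K_\mu$.
\end{proof}

\subsection{Existence of corners}

\begin{lm}\label{corner}
Let $(K,\Phi)$ be a $(\varrho,L)$-pair. There is $c=c(L)>0$ such that $\m_\mu(K)\ge c$ for all small $\mu$. Moreover, there are $e\in E$ and a point $z\in E$, interior to $K$ relative to $\Gamma$, such that
\[
\Phi(\xi)+e\cdot\xi\le\Phi(z)+e\cdot z-c\,\cN(\xi-z),\qquad\mbox{for every }\xi\in K .
\]
\end{lm}

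\begin{proof}
Let $\kappa=\kappa(L)\in(0,1)$ be small, and let $\mathcal C=E\cap[-\kappa,\kappa]^N$. For $e\in E$ we set
\[
\Phi_e(\xi)=\Phi(\xi)+e\cdot\xi,\qquad m_e=\max_K\Phi_e,\qquad V_e=m_e-\Phi_e .
\]
For $e\in\mathcal C$, the pair $(K,\Phi_e)$ is a $(\varrho,2L)$-pair, and $M_{\Phi_e}=M_\Phi$.

{\it Step 1: a maximum principle.} Let $e\in\mathcal C$. By \eqref{min}, $\Phi_e$ attains its maximum over $K$ at a point $z_e\in E$. For $\lambda,\lambda'\in[0,\kappa]$, consider
\[
\Phi_e(\xi)+\lambda\,\cN(\xi-z_e)+\lambda'\sum_{i\in I,\ p_i>2}\sqrt{g_i(\xi_i)} .
\]
The added terms are at most $C\kappa\varrho$ on $K$, so a maximum point $\widehat\xi$ is interior to $K$. Suppose that $\widehat\xi\notin E$. If we drop the terms of the sum with $\widehat\xi_i=0$, then $\widehat\xi$ is still a maximum point. The remaining terms of the sum are smooth and convex near $\widehat\xi$. By Lemma \ref{kato}, $\widehat\xi$ is then a touching point, against \eqref{min}. Thus the maximum is attained on $E$.

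Taking $\lambda=0$ and $\lambda'=\kappa$, we get $\kappa\sqrt{g_i}\le V_e$ on $K$, for $i\in I$ with $p_i>2$. Now fix a small $\mu>0$. Let $\lambda_e$ be the largest $\lambda\in(0,\kappa]$ such that
\begin{equation}\label{lam}
\lambda\,\cN(\xi-z_e)\le V_e(\xi)+\mu
\end{equation}
for all $\xi\in K\cap E$. The maximum principle with $\lambda'=0$ shows that \eqref{lam} then holds on the whole of $K$. In particular $\cN(\xi-z_e)\le2\mu/\lambda_e$ on $\{V_e\le\mu\}$. By Lemma \ref{dens},
\begin{equation}\label{mass}
\m_\mu\big(K\cap\{\cN(\cdot-z_e)\le2\mu/\lambda_e\}\big)\ge c\,\lambda_e^\omega .
\end{equation}

{\it Step 2: counting.} Let $\lambda\le\kappa$. We claim that the set $\{e\in\mathcal C:\lambda/2\le\lambda_e<\lambda\}$ has outer measure at most $C\lambda^{1-\omega}$ in $E$.

For such an $e$, there is $\xi\in K\cap E$ with $\lambda_e\,\cN(\xi-z_e)=V_e(\xi)+\mu$. Choose $j\in J$ with $d:=|\xi_j-z_{e,j}|\ge c_1\cN(\xi-z_e)$, where $c_1>0$ is a fixed constant. Then
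\[
d\ge c_1\mu/\lambda,\qquad V_e(\xi)<\lambda\,d/c_1 .
\]
Let $\sigma=c_1\mu/(4\lambda)$. Pick $t\in\sigma\mathbb Z$ between $z_{e,j}$ and $\xi_j$, with $0<|t-z_{e,j}|\le\sigma$. Put $h=2\lambda/c_1$, and consider the convex function $\psi(e')=m_{e'}-t\,e'_j$. Using $z_e$ as a competitor on one side and $\xi$ on the other, we find
\[
\psi(e+h\,\mathbf e_j)>\psi(e)\qquad\mbox{and}\qquad\psi(e-h\,\mathbf e_j)>\psi(e).
\]
For fixed $(j,t)$, these two inequalities define an open set of vectors $e$. On each line parallel to $\mathbf e_j$, its points lie within distance $h$ of any minimizer of $\psi$ on that line. So this set meets $\mathcal C$ in measure at most $C\lambda$.

By \eqref{mass}, the strip $\{|\xi_j-t|\le C\sigma\}$ has $\m_\mu$-measure at least $c\lambda^\omega$. For $t\in\sigma\mathbb Z$ these strips have bounded overlap. Hence at most $C\lambda^{-\omega}$ couples $(j,t)$ occur, and the claim is proved.

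{\it Step 3: conclusion.} Since $\omega<1$, we can sum over dyadic values of $\lambda$. We find $\lambda_0=\lambda_0(L)>0$ such that, for each small $\mu$, some $e=e(\mu)\in\mathcal C$ has $\lambda_e\ge\lambda_0$. The first assertion follows from \eqref{mass}.

Along a sequence $\mu\to0$, we have $e(\mu)\to e$ and $z_{e(\mu)}\to z$. The point $z$ maximizes $\Phi_e$ over $K$, so it is interior. Passing to the limit in \eqref{lam} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propK}]
Let $\Phi^*$ be a strictly admissible function touching $\Gamma$ at $z^*$. For small $\sigma$ and $\varrho$, the set $\Gamma\cap\{\cN(\cdot-z^*)\le\varrho\}$ and the function $\Phi^*-\sigma\,G(\cdot-z^*)$ form a $(\varrho,L)$-pair for some $L$. Lemma \ref{corner} gives a point $z\in\Gamma\cap\mathcal U\cap E$ and a function $\Phi=\Psi\circ\Theta_I$, strictly admissible near $z$, such that
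\[
-C_2\,\cN(\xi-z)\le\Phi(\xi)\le-c_2\,\cN(\xi-z),\qquad\mbox{for }\xi\in\Gamma\mbox{ near }z .
\]
Here we normalized $\Phi(z)=0$, and the first inequality comes from the smoothness of $\Psi$.

Let $\beta<1$ be as in Lemma \ref{kato}. Choose $t_0>0$ with $2c_3:=t_0^\beta-C_2t_0>0$. Then choose $0<t_-<t_0<t_+$ with $t_\pm^\beta-c_2t_\pm<c_3$. For small $r>0$, set
\[
K^r=\Gamma\cap\{t_-r\le\cN(\cdot-z)\le t_+r\},\qquad\Phi^r=\Phi+r^{1-\beta}\,\cN(\cdot-z)^\beta .
\]
Since $\Gamma$ is connected and is not a point, it contains a point with $\cN(\xi-z)=t_0r$. Hence $\max_{K^r}\Phi^r\ge2c_3r$, whereas $\Phi^r<c_3r$ on the relative boundary of $K^r$. By Lemma \ref{kato}, $\Phi^r$ is strictly admissible on $K^r$. On $K^r$, the derivatives of $r^{1-\beta}G(\cdot-z)^{\beta/2}$ are $O(1/r)$ with respect to the variables $g_i$, and $O(1)$ with respect to the variables $\xi_j$.

Thus $(K^r,\Phi^r)$ is a $(t_+r,L')$-pair, with $L'$ {\it independent of $r$}. By Lemma \ref{corner}, we have $\m_\mu(K^r)\ge c(L')$ once $\mu$ is small, depending on $r$. Take more than $1/c(L')$ values of $r$ for which the sets $K^r$ are disjoint, and then take $\mu$ small. This contradicts $\m_\mu(\Gamma)=1$.
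\end{proof}

\section{Proofs of the main results}\label{s6}
We decrease $c_0$ so that \eqref{G} implies \eqref{K} for $N<N_0$. The two theorems are proved together, so we assume \eqref{G} or \eqref{K}.

\begin{prop}\label{decay}
There is $\theta=\theta(N,\mathbf p,\gamma)\in(0,1)$ with the following property. Let $u$ be a smooth solution of a regular normalized equation in $Q_1$, with $|u_{x_i}|\le1$ for all $i$ and $\|f\|_{L^\gamma(Q_1)}\le1$. Then
\[
\osc_{Q_\theta}u_{x_i}\le2^{-p_N-1},\qquad i=1,\dots,N .
\]
\end{prop}
\begin{proof}
Otherwise there is a counterexample $u_k$ for each $\theta=1/k$. The function $k\,u_k(x/k)$ solves the same equation in $Q_k$, with a right-hand side of norm at most $k^{N/\gamma-1}$. A subsequence is therefore a blow-up sequence. This contradicts Proposition \ref{propK} or Proposition \ref{propG}, since $2^{-p_N-1}\ge1/8$ in the latter case.
\end{proof}

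We may assume that $(\theta/2)^{1-N/\gamma}\le1/2$. Let $u=u^\varepsilon$ be as in Lemma \ref{approx}. The constants below depend only on the quantities listed after \eqref{stima}.

\subsection{Uniform Lipschitz bound}
Let $d(x)={\rm dist}(x,\partial B_R)$ and $H(x)=\max_i\phi_i(0,|u_{x_i}(x)|)$. Let $x_0$ maximize $d^{p_N}H$, and call $T$ the maximum. We show that $T$ cannot be large.

Put $\Lambda=2^{p_N}H(x_0)$, which is large if $T$ is large. Then $t_i=t_i(0,\Lambda)$ is comparable to $\Lambda^{1/p_i}$. In $B_{d(x_0)/2}(x_0)$ we have $H\le\Lambda$, that is, $|u_{x_i}|\le t_i$ for every $i$. Consider \eqref{scal} with $z=0$ and $h=2^{p_N+2}(M+1)/\theta$. We have
\[
\frac h{t_i}\le C\,T^{-1/p_N}d(x_0),\qquad\|\widetilde f\|_{L^\gamma(Q_1)}\le C\,\Lambda^{N/\gamma-1}.
\]
So Proposition \ref{decay} applies to $\widetilde u$ if $T$ is large. By \eqref{ti}, $|\widetilde u_{y_i}(0)|\ge2^{-p_N}$ for some $i$. Therefore $|\widetilde u_{y_i}|\ge2^{-p_N-1}$ in $Q_\theta$, and
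\[
\osc u\ge2^{-p_N}\theta\,h=4(M+1).
\]
This contradicts \eqref{reg}. Hence $|\nabla u|\le L_0$ in $B_{R/2}$, for a constant $L_0\ge1$.

\subsection{Proof of Theorems G and K}
Let $x_0\in B_{R/4}$ and $z=\nabla u(x_0)$. Put $\Lambda_0=\max_i\phi_i(z,2L_0)$, which is bounded above and below by positive constants. For $n\ge0$ we set
\[
\Lambda_n=2^{-n}\Lambda_0,\qquad h_n=(\theta/2)^nh_0,\qquad t_i^n=t_i(z,\Lambda_n),\qquad\mathcal P_n=x_0+\prod_i\Big(-\frac{h_n}{t_i^n},\frac{h_n}{t_i^n}\Big).
\]
By \eqref{ti},
\[
2L_0\le t_i^0\le C,\qquad t_i^n/2\le t_i^{n+1}\le2^{-1/\overline p}\,t_i^n .
\]
In particular $\mathcal P_{n+1}-x_0\subset\theta\,(\mathcal P_n-x_0)$. We fix a constant $h_0>0$ so small that $\mathcal P_0\subset B_{R/2}$, and that the right-hand side of \eqref{scalf}, computed with $(h_n,\Lambda_n)$, is at most $1$ for every $n$. This is possible because $h_n^{1-N/\gamma}/\Lambda_n$ does not increase.

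We claim that $|u_{x_i}-z_i|\le t_i^n$ in $\mathcal P_n$ for all $i$. This holds for $n=0$. If it holds for $n$, then Proposition \ref{decay} applies to the rescaling \eqref{scal}, whose gradient vanishes at the origin. We get $|u_{x_i}-z_i|\le t_i^n/2\le t_i^{n+1}$ in $\mathcal P_{n+1}$, which proves the claim.

The box $\mathcal P_n$ contains the ball of radius $c\,(\theta/2)^n$ around $x_0$, and $t_i^n\le C\,2^{-n/\overline p}$. Therefore
\[
|\nabla u^\varepsilon(x)-\nabla u^\varepsilon(x_0)|\le C\,|x-x_0|^\alpha\quad\mbox{for }x,x_0\in B_{R/4},\qquad\alpha=\frac{\log2}{\overline p\,\log(2/\theta)} .
\]
The constants do not depend on $\varepsilon$. By Lemma \ref{approx} and the Arzel\`a--Ascoli theorem, we obtain \eqref{stima}. \qed

\appendix
\section{A weighted Kato inequality}\label{app}

\begin{lm}\label{alg}
Let $d_1,\dots,d_N>0$ with $\sum_id_i=1$. For every symmetric traceless matrix $S$ and every $y\in\R^N$,
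\[
|Sy|^2\le\Big(\sum_id_i(1-d_i)\,y_i^2\Big)\Big(\sum_i\frac{|S\mathbf e_i|^2}{d_i}\Big).
\]
\end{lm}
\begin{proof}
Let $|x|=1$, $m=\sum_id_ix_iy_i$ and $c_{ij}=x_iy_j+x_jy_i$. Since $\tr S=0$,
\[
Sy\cdot x=\sum_iS_{ii}(x_iy_i-m)+\sum_{i<j}S_{ij}c_{ij}.
\]
Moreover,
\[
\sum_i\frac{|S\mathbf e_i|^2}{d_i}=\sum_i\frac{S_{ii}^2}{d_i}+\sum_{i<j}\frac{d_i+d_j}{d_id_j}S_{ij}^2 .
\]
By the Cauchy--Schwarz inequality, it suffices to bound
\[
T=\sum_id_i(x_iy_i-m)^2+\sum_{i<j}\frac{d_id_j}{d_i+d_j}c_{ij}^2=\sum_{i<j}d_id_j\Big[(x_iy_i-x_jy_j)^2+\frac{c_{ij}^2}{d_i+d_j}\Big].
\]
We use the two relations
\[
(x_iy_i-x_jy_j)^2=(x_i^2+x_j^2)(y_i^2+y_j^2)-c_{ij}^2,\qquad\frac{d_id_j}{d_i+d_j}c_{ij}^2\le d_iy_i^2x_j^2+d_jy_j^2x_i^2 .
\]
Since $d_i+d_j\le1$, they give
\[
T\le\sum_{i}d_iy_i^2\sum_{j\ne i}\Big[d_j(x_i^2+x_j^2)+(1-d_i-d_j)x_j^2\Big]=\sum_id_i(1-d_i)\,y_i^2 .\qedhere
\]
\end{proof}

\end{document}
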